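\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\MA}{MA}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{From the Mahler inequality to Gaussian measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp form of the symmetric Mahler inequality in which the
dimension does not appear. Let $G$ be a standard Gaussian vector with law
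$\gamma$, let $K$ be a symmetric convex set, and let
$Z(K)=\E\exp\frac12 d(G,K)^2$. The functional Santal\'o inequality gives
$\gamma(K)Z(K)\le1$. We show that $\gamma(\frac\pi2K)Z(K)\ge1$. The dilation
$\frac\pi2$ is optimal, and the limit as $K$ shrinks to a point is the bound
$(\Vol K)(\Vol K^\circ)\ge4^n/n!$. It follows that the small-ball
probability of a Gaussian process is determined, up to a dilation and a
bounded factor, by the intrinsic volumes of its symmetric convex index set,
and that it obeys a contraction principle. There is also a sharp version for
sets without symmetry.

The proof combines the conformal lens from OpenAI's solution of the Mahler
conjecture with a weighted mass inequality. Finally we turn to Kuperberg's
conjecture for complex norms. We do not settle it, but we prove that it is
equivalent to the same Gaussian inequality with $\sqrt2$ in place of
$\frac\pi2$.
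\end{abstract}

\section{Introduction}

The Mahler volume of a convex body $K=-K\subset\R^n$ is
$$v(K)=(\Vol K)(\Vol K^\circ),$$
where $K^\circ$ is the polar body. By the Blaschke--Santal\'o inequality it is
largest for ellipsoids, so that $n!\,v(K)\le(2\pi)^n$. Bourgain and Milman
\cite{BM} proved that $n!\,v(K)\ge c^n$ for some $c>0$. Kuperberg \cite{Kup}
obtained $c=\pi$ from a Gauss linking integral, and Berndtsson \cite{Ber1}
recast his argument in complex analysis. The constant that Mahler predicted
was reached this year \cite{OAI1}.

\begin{theorem}[OpenAI]\label{th:mahler}
Every symmetric convex body $K\subset\R^n$ satisfies $v(K)\ge4^n/n!$.
\end{theorem}

Thus the volume of $K^\circ$ determines the volume of $K$ up to a factor of
$(\frac\pi2)^n$, or equivalently up to dilating $K$ by $\frac\pi2$. For
Gaussian measure these two kinds of error are very different. An exponential
factor is useless unless the measure is exponentially small, and it has no
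meaning in infinite dimensions. A dilation is meaningful at every scale. In
this article we prove the Mahler inequality for Gaussian measure, with a
dilation as the only error.

Throughout, a \emph{convex set} is closed and contains $0$ in its interior,
unless we say otherwise; it may be unbounded. Let $G$ be a standard Gaussian
vector in $\R^n$, let $\gamma$ be its law, and let $d$ be Euclidean distance.
The role of the polar volume is played by
$$Z(K)=\E\exp\tfrac12d(G,K)^2.$$
Indeed, we will see in Section~\ref{s:review} that if $K$ is bounded, then
\begin{equation}\label{e:limit}
\lim_{\eps\to0}\gamma(\lambda\eps K)\,Z(\eps K)
=\Bigl(\frac{\lambda}{2\pi}\Bigr)^nn!\,v(K).
\end{equation}
The upper bound is known. It is a case of the functional Santal\'o inequality
\cite{Ball,AKM,Leh2}.

\begin{theorem}[Ball; Artstein-Avidan, Klartag, Milman]\label{th:santalo}
If $K$ is a convex set and $\int_Kx\,d\gamma=0$, then $\gamma(K)Z(K)\le1$.
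\end{theorem}

\begin{theorem}[Main theorem]\label{th:main}
In any dimension, every symmetric convex set $K$ satisfies
$$\gamma\bigl(\tfrac\pi2K\bigr)\,Z(K)\ge1.$$
\end{theorem}

In other words,
$$\gamma(K)\le\frac1{Z(K)}\le\gamma\bigl(\tfrac\pi2K\bigr).$$
By \eqref{e:limit}, Theorem~\ref{th:main} contains Theorem~\ref{th:mahler},
and small cubes show that $\frac\pi2$ cannot be decreased in any dimension.
There is also equality at the opposite extreme, $K=\R^n$. For comparison, the
sharp functional Mahler inequality of \cite{OAI1} yields
$\gamma(K)Z(K)\ge(\frac2\pi)^n$. This follows from Theorem~\ref{th:main} and
the crude estimate $\gamma(\frac\pi2K)\le(\frac\pi2)^n\gamma(K)$.

The theorem has a version for functions. Let
$Qf(p)=\inf_x\bigl(f(x)+\frac12|p-x|^2\bigr)$. The symmetric form
\cite{AKM,Leh1} of Maurey's property $(\tau)$ \cite{Mau} says that
$\E e^{-f(G)}\,\E e^{Qf(G)}\le1$ when $f$ is even. For convex functions it
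can be reversed.

\begin{corollary}\label{c:tau}
If $f:\R^n\to\R$ is even and convex, then
$\E e^{-f(2G/\pi)}\;\E e^{Qf(G)}\ge1$.
\end{corollary}

Our next corollaries concern the small-ball probability
$$B_T(\eps)=\mathbb{P}\Bigl(\sup_{t\in T}G\cdot t\le\eps\Bigr)$$
of the Gaussian process indexed by a compact convex $T=-T$, which need not
have interior points. Let $V_j(T)$ be the $j$th intrinsic volume of $T$, and
let
$$\cV_T(r)=\sum_{j\ge0}j!\,V_j(T)\Bigl(\frac{r}{\sqrt{2\pi}}\Bigr)^j.$$

\begin{corollary}\label{c:small}
For every $\eps>0$ and $0<\theta<1$,
$$(1-\theta)\,\cV_T\Bigl(\frac\theta\eps\Bigr)\le\frac1{B_T(\eps)}
\le\cV_T\Bigl(\frac{\pi}{2\eps}\Bigr).$$
\end{corollary}

The new half is the second inequality. Its leading term as $\eps\to0$ is the
Mahler inequality. Both halves pass to symmetric convex subsets of Hilbert
space by monotone convergence, since there $V_j$ and $1/B_T$ are suprema over
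finite-dimensional subsets. The classical result in this direction is the
theorem of Kuelbs and Li \cite{KL}, which compares $\log B_T$ with the metric
entropy of $T$. Corollary~\ref{c:small} controls the probability itself.
Combined with a theorem of Mourtada \cite{Mou}, it gives a comparison
principle.

\begin{corollary}\label{c:contract}
Let $T,T'\subset\R^n$ be compact, convex, and symmetric. If
$T'\subseteq\varphi(T)$ for some $1$-Lipschitz map $\varphi:T\to\R^n$, not
necessarily linear, then $B_{T'}(\pi\eps)\ge\frac12B_T(\eps)$ for all
$\eps>0$.
\end{corollary}

Without symmetry, the same method proves another sharp inequality.

\begin{theorem}\label{th:asym}
Every convex set $K$ satisfies $\gamma\bigl(\pi(K\cap-K)\bigr)\,Z(K)\ge1$.
The constant $\pi$ cannot be decreased.
\end{theorem}

Together with Theorem~\ref{th:santalo}, this yields a Gaussian analogue of an
inequality of Milman and Pajor \cite{MP}: if $\int_Kx\,d\gamma=0$, then
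$\gamma(K)\le\gamma(\pi(K\cap-K))$.

The Mahler conjecture for asymmetric bodies was also solved this year
\cite{OAI2}, but a variant posed in \cite{Kup} remains open. A \emph{complex
convex body} is the unit ball of a norm on $\C^n$. Let $D\subset\C$ be the
closed unit disk, so that $v(D^n)=(2\pi^2)^n/(2n)!$.

\begin{conjecture}[Kuperberg]\label{c:complex}
Every complex convex body $K\subset\C^n$ satisfies $v(K)\ge v(D^n)$.
\end{conjecture}

\begin{theorem}\label{th:complex}
Conjecture~\ref{c:complex} holds in all dimensions if and only if
$$\gamma(\sqrt2K)\,Z(K)\ge1$$
for all complex convex bodies $K$ in all dimensions.
\end{theorem}

We have neither proved nor disproved Conjecture~\ref{c:complex}. For complex
bodies we have only the constant $\frac\pi2\approx1.571$ of
Theorem~\ref{th:main}, where $\sqrt2\approx1.414$ is wanted.

\begin{remark}
The proof of Theorem~\ref{th:main} does not quote Theorem~\ref{th:mahler},
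but its central device is taken from \cite{OAI1}. That device is to
complexify each slab of a polytope to a certain conformal lens, found by Gross
\cite{Gross}, and to apply a Lelong-type mass bound to high powers of the
inverse conformal map. The symplectic viewpoint comes from
\cite{AKO,Kar,OAI3}. What we add is a quadratic term that stays fixed as the
powers grow. The potential then has terms with very different orders of
vanishing, and the bound in terms of the lowest order is too weak. We replace
it by the weighted bound in Lemma~\ref{l:mass}.
\end{remark}

\section{A review}\label{s:review}

In this section we collect standard facts and restate the main theorem as a
bound on volumes in $\R^n\times\R^n$.

Let $h_K$ be the support function of a convex set $K$, and define
\begin{equation}\label{e:psi}
\psi_K(p)=\max_{x\in K}\bigl(x\cdot p-\tfrac12|x|^2\bigr)
=\tfrac12|p|^2-\tfrac12d(p,K)^2
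=\min_t\bigl(\tfrac12|p-t|^2+h_K(t)\bigr).
\end{equation}
The last equality holds because the Legendre transform takes sums to infimal
convolutions. The function $\psi_K$ is non-negative, increases with $K$, and
grows at least linearly. We have
$$Z(K)=(2\pi)^{-n/2}\int_{\R^n}e^{-\psi_K(p)}\,dp.$$
If $K$ is bounded, then $\psi_{\eps K}=\eps h_K+O(\eps^2)$ uniformly, while
$\int e^{-h_K}=n!\Vol K^\circ$. This proves \eqref{e:limit}.

Given $\lambda>0$, let
$$H_\lambda(x,p)=\tfrac12\lambda^2|x|^2+\psi_K(p).$$
For any measurable $A\subseteq\R^n$,
\begin{equation}\label{e:phase}
\gamma(\lambda A)\,Z(K)=\Bigl(\frac\lambda{2\pi}\Bigr)^n
\int_{A\times\R^n}e^{-H_\lambda}\,dx\,dp.
\end{equation}
We will prove a bound on every sublevel set:
\begin{equation}\label{e:level}
\Vol\{(x,p)\in(K\cap-K)\times\R^n: H_\lambda(x,p)\le E\}
\ge\frac1{n!}\Bigl(\frac{2\pi E}\lambda\Bigr)^n\qquad(E>0).
\end{equation}
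Here $\lambda=\frac\pi2$ if $K$ is symmetric, and $\lambda=\pi$ in general.
Integrating \eqref{e:level} against $e^{-E}dE$ and using \eqref{e:phase}
gives the inequalities in Theorems~\ref{th:main} and~\ref{th:asym}.

It suffices to prove \eqref{e:level} for polyhedra. For $K$ is the
intersection of a decreasing sequence of polyhedra $K_i$, which are symmetric
if $K$ is. Since $\psi_{K_i}\ge\psi_K$, the bound for $K_i$ implies the same
bound for the set of $(x,p)\in(K_i\cap-K_i)\times\R^n$ with
$\frac12\lambda^2|x|^2+\psi_K(p)\le E$. These sets are bounded and decrease
to the one in \eqref{e:level}.

The \emph{Wills functional} of a compact set $T\subset\R^n$, in a Gaussian
normalization, is
$$W(T)=(2\pi)^{-n/2}\int e^{-d(p,T)^2/2}\,dp.$$
If $T$ is convex, then $W(T)=\sum_j(2\pi)^{-j/2}V_j(T)$ by a formula of
Hadwiger \cite{Had}. Hence
\begin{equation}\label{e:wills}
\cV_T(r)=\int_0^\infty e^{-s}\,W(srT)\,ds.
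\end{equation}
Mourtada's theorem \cite{Mou} states that $W(\varphi(T))\le W(T)$ for every
$1$-Lipschitz map $\varphi:T\to\R^n$. We use it only for
Corollary~\ref{c:contract}.

Finally, the \emph{lens} $L$ of \cite{Gross,OAI1} is the image of the open
unit disk under
$$F(\zeta)=\frac8{\pi^2}\sum_{k\ge0}\frac{\zeta^{2k+1}}{(2k+1)^2}.$$
The function $\zeta F'(\zeta)=\frac8{\pi^2}\artanh\zeta$ maps the disk
conformally onto a strip, which is starlike. By Alexander's theorem
\cite[\S2.5]{Duren}, $F$ is univalent and $L$ is convex. The coefficients of
$F$ are non-negative and sum to $1$. So $L$ lies in the strip $|\Re z|<1$, it
is symmetric about the real axis, and its upper half is the image of the upper
half of the disk.

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

The plan is to map a region of $\C^n$ injectively into the set in
\eqref{e:level}. The Jacobian of the map will be a complex Monge--Amp\`ere
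density, whose integral has a lower bound that does not depend on $K$.

For a smooth real function $\Phi$ on an open subset of $\C^n$, we write
$\Phi_j$ and $\Phi_{\bar k}$ for its derivatives in $z_j$ and $\bar z_k$, and
we let
$$\MA(\Phi)=\det(4\Phi_{j\bar k})\,dx\,dy,\qquad z=x+iy.$$
This measure is natural under holomorphic changes of coordinates.

\begin{lemma}\label{l:mass}
Let $\Omega\subseteq\C^n$ be an open set that contains $0$, and let
$g_1,\ldots,g_N$ be holomorphic functions on $\Omega$ that vanish at $0$. Let
$\lambda,C>0$, let $m\ge1$ be an integer, and put
$$\Phi=\frac\lambda4|z|^2+\frac C{2m}\sum_i|g_i|^{2m},\qquad
\mu=\frac\lambda2|z|^2+C\sum_i|g_i|^{2m}.$$
If $t>0$ and $\{z\in\Omega:\mu\le t\}$ is compact, then
$$\int_{\{\mu\le t\}}\MA(\Phi)\ge\frac{(2\pi t)^n}{n!}.$$
\end{lemma}

\begin{remark}
The lemma belongs with Demailly's generalized Lelong numbers \cite{Dem}. The
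first computation in the proof is the one by which Berndtsson \cite{Ber2}
showed that the velocity of a geodesic of K\"ahler metrics has a constant
distribution. The second is a case of the Duistermaat--Heckman formula
\cite{DH}.
\end{remark}

\begin{proof}
Let $\beta:\R\to[0,1]$ be smooth, non-increasing, and zero on $[t,\infty)$.
Consider any smooth one-parameter family of pairs $(\Psi,\nu)$ of real
functions, with $(\Psi_{j\bar k})$ positive definite and with $\{\nu\le t\}$
inside a fixed compact set. Let $(\Psi^{j\bar k})$ be the inverse of the
complex Hessian. The cofactor matrix of a complex Hessian is divergence-free,
so one integration by parts gives
\begin{equation}\label{e:variation}
\Bigl(\int\beta(\nu)\MA(\Psi)\Bigr)^{\textstyle\cdot}
=\int\beta'(\nu)\Bigl(\dot\nu-\sum_{j,k}\Psi^{j\bar k}\nu_j\dot\Psi_{\bar k}
\Bigr)\MA(\Psi).
\end{equation}
We apply this formula twice.

First, for $s\ge0$ let
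$$\Phi^s=\frac\lambda4e^{2s}|z|^2+\frac C{2m}e^{2ms}\sum_i|g_i|^{2m},\qquad
I(s)=\int_\Omega\beta(\dot\Phi^s)\MA(\Phi^s).$$
Then $\dot\Phi^s\ge\dot\Phi^0=\mu$, so \eqref{e:variation} applies with
$\nu=\dot\Phi^s$. We can write $\Phi^s=\sum_ae^{w_as}|f_a|^2$ with each $f_a$
holomorphic. For $\xi\in\C^n$ let
$\partial_\xi=\sum\xi_j\,\partial/\partial z_j$. By the Cauchy--Schwarz
inequality,
$$|\partial_\xi\dot\Phi^s|^2
=\Bigl|\sum_aw_ae^{w_as}\bar f_a\,\partial_\xi f_a\Bigr|^2
\le\ddot\Phi^s\sum_{j,k}\Phi^s_{j\bar k}\xi_j\bar\xi_k.$$
Since this holds for every $\xi$, the expression in parentheses on the right
of \eqref{e:variation} is non-negative. As $\beta'\le0$, the function $I$ is
non-increasing.

Now substitute $z\mapsto e^{-s}z$ in $I(s)$, and let $\ell_i$ be the linear
part of $g_i$ at $0$. For $0\le\theta\le1$, put
$$\Psi^\theta=\frac\lambda4|z|^2+\frac{\theta C}{2m}\sum_i|\ell_i|^{2m},\qquad
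\nu^\theta=\frac\lambda2|z|^2+\theta C\sum_i|\ell_i|^{2m}.$$
As $s\to\infty$, the functions $\Phi^s(e^{-s}z)$ and $\dot\Phi^s(e^{-s}z)$
converge to $\Psi^1$ and $\nu^1$, with all derivatives, on compact subsets of
$\C^n$. By Fatou's lemma,
$$I(0)\ge\int_{\C^n}\beta(\nu^1)\MA(\Psi^1).$$

Second, we apply \eqref{e:variation} to $(\Psi^\theta,\nu^\theta)$. Euler's
identity gives $\nu=2\sum_k\bar z_k\Psi_{\bar k}$, and so
$\nu_j=2\sum_k\Psi_{j\bar k}\bar z_k$. Therefore
$$\sum_{j,k}\Psi^{j\bar k}\nu_j\dot\Psi_{\bar k}
=2\sum_k\bar z_k\dot\Psi_{\bar k}=\dot\nu,$$
and the integral does not depend on $\theta$. Taking $\theta=0$, we obtain
$$\int_{\{\mu\le t\}}\MA(\Phi)\ge I(0)\ge
\lambda^n\int_{\C^n}\beta\bigl(\tfrac\lambda2|z|^2\bigr)\,dx\,dy.$$
The right side tends to $(2\pi t)^n/n!$ as $\beta$ increases to the indicator
function of $(-\infty,t)$.
\end{proof}

The next lemma is the source of the constant $\frac\pi2$. It rests on an
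identity. If $g$ is a univalent function of $z=x+iy\in\C$, and if
$\phi_m=|g|^{2m}/2m$ and $\sigma=g/g'$, then direct differentiation gives
\begin{equation}\label{e:flux}
\Delta\phi_m=2m|g|^{2m-2}|g'|^2,\qquad
\partial_y|g|^{2m}=(\Im\sigma)\,\Delta\phi_m.
\end{equation}

\begin{lemma}\label{l:lens}
Let $g=F^{-1}$, and for $x+iy\in L$ let
$$P_m(x+iy)=\int_0^y\Delta\phi_m(x+i\eta)\,d\eta.$$
For each $0<\delta<1$ there is a sequence $\eps_m\to0$ such that
$$|P_m|\le\frac{\pi}{2(1-\delta)}|g|^{2m}+\eps_m$$
everywhere on $L$.
\end{lemma}

\begin{proof}
By symmetry we can take $y\ge0$. Let $w=a+ib=\artanh g$, so that
$0\le b<\frac\pi4$ and $\sigma=\frac8{\pi^2}w$. By \eqref{e:flux}, $|g|$
increases along the segment of integration. Let $b_0=(1-\delta)\frac\pi4$.
Where $b\ge b_0$ we have $\Im\sigma\ge(1-\delta)\frac2\pi$. By \eqref{e:flux}
again, this part of the segment contributes at most
$\frac\pi{2(1-\delta)}|g(x+iy)|^{2m}$.

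It remains to show that the part where $b\le b_0$ contributes $o(1)$,
uniformly in $x$ and $y$. We have
$$dz=\sigma\,\frac{dg}g=\frac{16}{\pi^2}\,\frac{w\,dw}{\sinh2w}.$$
Along a vertical line, therefore,
$$\frac{db}{dy}=\frac{\pi^2}{16}\Re\frac{\sinh2w}w
=\frac{\pi^2}{16}\,\frac M{|w|^2}>0,$$
where
$$M=a\sinh2a\,\cos2b+b\cosh2a\,\sin2b.$$
So we can use $b\in[0,b_0]$ as the variable of integration, and
$$\Delta\phi_m\,dy=\frac{2m|g|^{2m}}{|\sigma|^2}\,dy
=\frac{\pi^2}2\,\frac{m|g|^{2m}}M\,db.$$
We claim that $m|g|^{2m}/M\to0$ uniformly on the strip $0\le b\le b_0$. Since
$g=\tanh w$,
$$m|g|^{2m}\le\frac1{1-|g|^2}=\frac{\cosh2a+\cos2b}{2\cos2b}
\le\frac{\cosh2a}{\cos2b_0}.$$
Hence
$$\frac{m|g|^{2m}}M\le\frac1{a\tanh2a\,\cos^22b_0},$$
which is small for large $|a|$, whatever $m$ is. On a bounded part of the
strip, $|g|$ is bounded away from $1$, so $m|g|^{2m-2}\to0$ uniformly. There
$|g|^2/M$ is bounded, because $M\ge2a^2\cos2b_0+b\sin2b$ is at least a
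constant times $|w|^2$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\lambda=\frac\pi2$. By Section~\ref{s:review}, it is enough to prove
\eqref{e:level} for
$$K=\{x\in\R^n:|b_i\cdot x|\le1\text{ for }i=1,\ldots,N\}.$$
Extend each $x\mapsto b_i\cdot x$ complex-linearly, and let
$$\Omega=\{z\in\C^n:b_i\cdot z\in L\text{ for all }i\}.$$
This is an open convex neighborhood of $0$, and $x\in K$ whenever
$x+iy\in\Omega$.

Given $E$, choose $0<t<E/\lambda$, then $C>t$, and then $\delta$ such that
$\lambda t/(1-\delta)<E$. Define $\Phi$ and $\mu$ as in Lemma~\ref{l:mass},
with $g_i(z)=g(b_i\cdot z)$. On the set $\{\mu\le t\}$, the point $z$ is
bounded and $|g_i|^{2m}\le t/C<1$. Thus each $b_i\cdot z$ stays in a compact
subset of $L$, and $\{\mu\le t\}$ is compact.

Define $\Theta:\Omega\to K\times\R^n$ by
$$\Theta(x+iy)=(x,p),\qquad p=\lambda y+C\sum_iP_m(b_i\cdot z)\,b_i.$$
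Because the vectors $b_i$ are real,
$$\frac{\partial p}{\partial y}
=\lambda I+C\sum_i\Delta\phi_m(b_i\cdot z)\,b_ib_i^{\mathsf T}
=(4\Phi_{j\bar k}).$$
This matrix is positive definite and the slices of $\Omega$ at fixed $x$ are
convex. So $\Theta$ is injective, and it pulls back Lebesgue measure to
$\MA(\Phi)$. By Lemma~\ref{l:mass},
$$\Vol\Theta(\{\mu\le t\})\ge\frac{(2\pi t)^n}{n!}.$$

On the other hand, $h_K(\pm b_i)\le1$. By \eqref{e:psi} and
Lemma~\ref{l:lens},
$$H_\lambda(x,p)\le\tfrac12\lambda^2|x|^2+\tfrac12\lambda^2|y|^2
+C\sum_i|P_m(b_i\cdot z)|\le\frac{\lambda\mu}{1-\delta}+NC\eps_m.$$
When $m$ is large, this is less than $E$ throughout $\{\mu\le t\}$. Letting
$t\to E/\lambda$ proves \eqref{e:level}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:tau}]
We adapt the passage from bodies to functions in \cite{AKM,FM}. Let
$\lambda=\frac\pi2$ and suppose that $f(0)=0$, so that $f\ge0$. Let
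$$A=\{(x,u)\in\R^n\times\R^m:\|u\|_\infty\le1-f(x)/m\}.$$
Apply Theorem~\ref{th:main}, in the form given by \eqref{e:phase}, to the set
$\{(x,\eps u):(x,u)\in A\}$. After rescaling $u$ and its dual variable $\xi$,
the terms $\eps^2|u|^2$ tend to $0$ uniformly as $\eps\to0$. We obtain
$$4^{n+m}\le\int_Ae^{-\lambda^2|x|^2/2}\,dx\,du\,
\int e^{-\chi(p,\xi)}\,dp\,d\xi,$$
where
$$\chi(p,\xi)=\|\xi\|_1+\max_{f(x)\le m}
\Bigl(x\cdot p-\tfrac12|x|^2-\frac{\|\xi\|_1}mf(x)\Bigr).$$
The first integral is at most $2^m\int e^{-\lambda^2|x|^2/2-f(x)}dx$. For the
second, let
$$\chi_m(p)=\max_{f(x)\le m}\bigl(x\cdot p-\tfrac12|x|^2-f(x)\bigr)\ge0,
\qquad\theta=\max(1,\|\xi\|_1/m).$$
Then
$\chi(p,\xi)-\|\xi\|_1\ge\theta\chi_m(p/\theta)\ge\chi_m(p/\theta)$. So the
second integral is at most
$$2^m\,\E\max(1,\tau_m/m)^n\int e^{-\chi_m},$$
where $\tau_m$ is a sum of $m$ independent standard exponential variables. As
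$m\to\infty$, the expectation tends to $1$, and the integrable functions
$e^{-\chi_m(p)}$ decrease to $e^{-|p|^2/2+Qf(p)}$. Thus
$$4^n\le\int e^{-\lambda^2|x|^2/2-f(x)}\,dx\int e^{-|p|^2/2+Qf(p)}\,dp
=4^n\,\E e^{-f(G/\lambda)}\,\E e^{Qf(G)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:small} and~\ref{c:contract}]
We have $B_T(\eps)=\gamma(\eps T^\circ)$. The support function of
$\eps T^\circ$ is the gauge of $T/\eps$, so by \eqref{e:psi},
$$e^{-\psi_{\eps T^\circ}(p)}=\sup_{s\ge0}e^{-s}e^{-d(p,\,sT/\eps)^2/2}.$$
The last factor increases with $s$. Hence the supremum over $s$ is at most
the integral over $s$, and \eqref{e:wills} gives
$$\sup_{s\ge0}e^{-s}\,W(sT/\eps)\le Z(\eps T^\circ)\le\cV_T(1/\eps).$$
By Theorem~\ref{th:main},
$1/B_T(\eps)\le Z(\frac{2\eps}\pi T^\circ)\le\cV_T(\frac\pi{2\eps})$. By
Theorem~\ref{th:santalo}, $W(s\theta T/\eps)\le e^{s\theta}/B_T(\eps)$.
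Integrating this against $e^{-s}ds$ completes the proof of
Corollary~\ref{c:small}.

If $T'\subseteq\varphi(T)$, then $W(sT')\le W(sT)$ for all $s>0$, by
Mourtada's theorem for the map $x\mapsto s\varphi(x/s)$. Therefore
$$\frac1{B_{T'}(\pi\eps)}\le\cV_{T'}\Bigl(\frac1{2\eps}\Bigr)
\le\cV_T\Bigl(\frac1{2\eps}\Bigr)\le\frac2{B_T(\eps)}.\qedhere$$
\end{proof}

\section{Other convex sets}\label{s:other}

If $K$ is cut out by half-spaces $b_i\cdot x\le1$, then $h_K(-b_i)$ can be
large, and we need the coefficients of the $b_i$ in the map $\Theta$ to be
non-negative. This calls for a lens that has no lower boundary.

\begin{proof}[Proof of Theorem~\ref{th:asym}]
Let $\lambda=\pi$ and $K=\{x:b_i\cdot x\le1\text{ for }i=1,\ldots,N\}$. The
function $g(z)=e^{-i\pi z/2}-1$ maps the convex domain
$$L'=\bigl\{x+iy:|x|<1,\ e^{\pi y/2}<2\cos\tfrac{\pi x}2\bigr\}$$
conformally onto the unit disk, and $g(0)=0$. Define $\Omega$, $t$, $C$,
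$\delta$, $\Phi$, and $\mu$ as in the proof of Theorem~\ref{th:main}, using
$L'$ and this $g$. Now $x\in K\cap-K$ whenever $x+iy\in\Omega$. Since
$\mu\ge\frac\lambda2|z|^2$, there is a $Y>0$, independent of $m$, such that
$\{\mu\le t\}$ lies in the convex set
$$\Omega_Y=\{z\in\Omega:b_i\cdot y>-Y\text{ for all }i\}.$$
On the bounded domain $L'_Y=L'\cap\{y>-Y\}$, let
$$P_m(x+iy)=\int_{-Y}^y\Delta\phi_m(x+i\eta)\,d\eta\ge0.$$

In the notation of \eqref{e:flux},
$$\Im\sigma=\frac2\pi\Re\frac g{1+g}
=\frac1\pi\bigl(1-e^{-\pi y}(1-|g|^2)\bigr).$$
So at each point of $L'_Y$, either $\Im\sigma\ge(1-\delta)/\pi$, or
$|g|^2\le1-\delta e^{-\pi Y}$. At points of the second kind, both
$\Delta\phi_m$ and $\partial_y|g|^{2m}$ tend to $0$ uniformly. It follows that
$$\Delta\phi_m\le\frac\pi{1-\delta}\,\partial_y|g|^{2m}+o(1),\qquad
0\le P_m\le\frac\pi{1-\delta}|g|^{2m}+o(1),$$
uniformly on $L'_Y$. Define $\Theta$ on $\Omega_Y$ by the same formula as
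before. Since $P_m\ge0$, the estimate for $H_\lambda$ needs only
$h_K(b_i)\le1$, and the rest of the proof of \eqref{e:level} is unchanged.

For sharpness, let $K=\{x:x_1\le\eps\}$ with $\eps\to0$. Then
$Z(K)\sim1/(\sqrt{2\pi}\,\eps)$ and
$\gamma(\lambda(K\cap-K))\sim2\lambda\eps/\sqrt{2\pi}$. The product tends to
$\lambda/\pi$.
\end{proof}

We turn to complex bodies. We regard $\C^n$ as $\R^{2n}$, with its real dot
product and its standard Gaussian measure. Theorem~\ref{th:complex} holds
because the Gaussian product is itself a limit of Mahler volumes.

\begin{lemma}\label{l:clt}
Let $K\subset\C^n$ be a complex convex body. Define $A:(\C^n)^N\to\C^n$ and a
complex convex body $K_N$ by
$$A(z^1,\ldots,z^N)=\sqrt{2/N}\,(z^1+\cdots+z^N),\qquad
K_N=\{z\in D^{nN}:Az\in K\}.$$
Then
$$\lim_{N\to\infty}\frac{v(K_N)}{v(D^{nN})}=\gamma(\sqrt2K)\,Z(K).$$
\end{lemma}

\begin{proof}
A uniform point of $D$ has covariance $\frac14I$. By the central limit
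theorem, $\Vol K_N/\Vol D^{nN}\to\gamma(\sqrt2K)$.

The support function of $K_N$ is
$$h_{K_N}(w)=\min_{t\in\C^n}\bigl(\|w-A^*t\|_1+h_K(t)\bigr),$$
where $\|\cdot\|_1$ is the complex $\ell^1$ norm. Let $X\in\C^{nN}$ have
independent coordinates with density $e^{-|w|}/2\pi$, and let
$\Lambda_N(t)=\|X\|_1-\|X-A^*t\|_1$. Then
\begin{equation}\label{e:dual}
\frac{\Vol K_N^\circ}{\Vol(D^{nN})^\circ}
=\frac{\int e^{-h_{K_N}}}{\int e^{-\|w\|_1}}
=\E\sup_te^{\Lambda_N(t)-h_K(t)}.
\end{equation}

We expand $\Lambda_N$ as in the theory of least absolute deviations
\cite{Pol}. For $w,a\in\C$ with $w\ne0$, let
$$\rho(w,a)=|w-a|-|w|+a\cdot\frac w{|w|},\qquad\text{so that}\qquad
0\le\rho(w,a)\le\frac{|a|^2}{2|w|}.$$
Let $U$ be the vector with coordinates $X_j/|X_j|$, and let $S_N=AU$. Then
$$\Lambda_N(t)=S_N\cdot t-\rho_N(t),\qquad
\rho_N(t)=\sum_j\rho\bigl(X_j,(A^*t)_j\bigr).$$
The vectors $S_N$ converge in law to $G$, and they are uniformly subgaussian
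by Hoeffding's inequality. For $a\in\C$, let $a_\perp$ be the component of
$a$ orthogonal to $X_1$. By dominated convergence,
$N\rho(X_1,\sqrt{2/N}\,a)\to|a_\perp|^2/|X_1|$ in $L^1$. This limit has mean
$\frac12|a|^2$, because $\E|X_1|^{-1}=1$. By the law of large numbers,
$\rho_N(t)\to\frac12|t|^2$ in probability for each $t$. The functions $\rho_N$
are convex, so the convergence is uniform on compact sets, in probability
\cite{Pol}. Since $\Lambda_N(t)\le S_N\cdot t$, we also have uniform
integrability. So for each $r$,
\begin{equation}\label{e:trunc}
\E\sup_{|t|\le r}e^{\Lambda_N(t)-h_K(t)}\longrightarrow
\E\sup_{|t|\le r}e^{G\cdot t-|t|^2/2-h_K(t)}.
\end{equation}
By \eqref{e:psi}, the right side increases to $Z(K)$ as $r\to\infty$.

To control large $t$, tile $\C^n$ by unit cubes $J$. The quantity
$$\E\sup_{t\in J}e^{\Lambda_N(t)}
=(2\pi)^{-nN}\int\sup_{t\in J}e^{-\|w-A^*t\|_1}\,dw$$
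is the same for every cube, by translation invariance. For the cube at the
origin it is bounded independently of $N$, since
$\Lambda_N(t)\le S_N\cdot t$. So the range $|t|>r$ adds to \eqref{e:dual} at
most a constant times $\sum e^{-\min_Jh_K}$, summed over the cubes that meet
this range. This sum tends to $0$ as $r\to\infty$. With \eqref{e:trunc}, it
follows that \eqref{e:dual} converges to $Z(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complex}]
Conjecture~\ref{c:complex} for the bodies $K_N$ implies the Gaussian
inequality for $K$, by Lemma~\ref{l:clt}. Conversely, \eqref{e:limit} in real
dimension $2n$ gives
$$\lim_{\eps\to0}\gamma(\sqrt2\eps K)\,Z(\eps K)
=\frac{(2n)!\,v(K)}{(2\pi^2)^n}=\frac{v(K)}{v(D^n)}.\qedhere$$
\end{proof}

For example, let $K=rD\subset\C$. Then $\gamma(\sqrt2K)=1-e^{-r^2}$ and
$Z(K)=1+r^{-2}e^{-r^2/2}$, so
\begin{equation}\label{e:disk}
\gamma(\sqrt2K)\,Z(K)=1+e^{-r^2}\Bigl(\frac{\sinh(r^2/2)}{r^2/2}-1\Bigr).
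\end{equation}
This is greater than $1$, as the conjecture predicts, but it is only
$1+r^4/24+O(r^6)$ as $r\to0$. So a thin slab of a high-dimensional polydisk
around the hyperplane $\sum z_j=0$ has asymptotically the same Mahler volume
as the whole polydisk.

\begin{remark}
The argument of Lemma~\ref{l:clt} can be repeated over $\R$, with the cube in
place of the polydisk and $N^{-1/2}$ in place of $\sqrt{2/N}$. The remainder
$\rho(X_1,a)$ then has mean $\frac12a^2+O(|a|^3)$ and variance $O(|a|^3)$, and
the limit is $\gamma(\sqrt3K)Z(K)$. In this way the statement of
Theorem~\ref{th:mahler} implies Theorem~\ref{th:main} with the weaker constant
$\sqrt3$. Correspondingly, thin diagonal slabs of the cube exceed the minimum
Mahler volume by a factor that tends to $\sqrt{12}/\pi\approx1.10$.
\end{remark}

\section{Open problems}

\subsection{Loose ends}

Theorem~\ref{th:asym} implies that $\gamma(\pi K)Z(K)\ge1$ for every convex
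set $K$. In this weaker statement we do not expect $\pi$ to be optimal. Small
simplices in high dimensions show, by \eqref{e:limit}, that the constant must
be at least $2\pi/e$. If $2\pi/e$ suffices, the result would be a
dimension-free counterpart of \cite{OAI2}.

We do not know whether Corollary~\ref{c:contract} holds in the cleaner form
$B_{T'}(\frac\pi2\eps)\ge B_T(\eps)$. For convex bodies it does hold to
leading order as $\eps\to0$, by Theorem~\ref{th:mahler} and the
Blaschke--Santal\'o inequality, since a contraction cannot increase volume.

\subsection{Outlook}

The main problem is still Conjecture~\ref{c:complex}. The number $\sqrt2$
enters Theorem~\ref{th:complex} in two ways. In \eqref{e:limit} it comes from
the Mahler volume of the polydisk, while in Lemma~\ref{l:clt} it is the ratio
of the standard deviations of the circle and the disk. Over $\R$ the two
numbers are $\frac\pi2$ and $\sqrt3$, and the gap between them leaves room for
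an argument that loses something on diagonal slabs of the cube. Over $\C$,
equation \eqref{e:disk} shows that there is no such room.

Nor can the conjecture follow from a symplectic ball in $K\times K^\circ$,
whose capacity is $4$ for complex and real bodies alike \cite{AKO,OAI3}. A
proof would have to be sharp for polydisks, for their iterated $\ell^1$ and
$\ell^\infty$ sums, and in the central limit. For a disproof, it would be
enough to find one complex convex body with $\gamma(\sqrt2K)Z(K)<1$.

\begin{thebibliography}{99}
\small

\bibitem{AKO} S. Artstein-Avidan, R. Karasev, and Y. Ostrover, \emph{From
symplectic measurements to the Mahler conjecture}, Duke Math. J. \textbf{163}
(2014), 2003--2022.

\bibitem{AKM} S. Artstein-Avidan, B. Klartag, and V. Milman, \emph{The
Santal\'o point of a function, and a functional form of the Santal\'o
inequality}, Mathematika \textbf{51} (2004), 33--48.

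\bibitem{Ball} K. Ball, \emph{Isometric problems in $\ell_p$ and sections of
convex sets}, Ph.D. thesis, Cambridge, 1986.

\bibitem{Ber1} B. Berndtsson, \emph{Complex integrals and Kuperberg's proof of
the Bourgain--Milman theorem}, arXiv:2008.00838.

\bibitem{Ber2} B. Berndtsson, \emph{Probability measures related to geodesics
in the space of K\"ahler metrics}, arXiv:0907.1806.

\bibitem{BM} J. Bourgain and V. Milman, \emph{New volume ratio properties for
convex symmetric bodies in $\R^n$}, Invent. Math. \textbf{88} (1987),
319--340.

\bibitem{Dem} J.-P. Demailly, \emph{Monge--Amp\`ere operators, Lelong numbers
and intersection theory}, in Complex Analysis and Geometry, Plenum, 1993,
115--193.

\bibitem{DH} J. J. Duistermaat and G. J. Heckman, \emph{On the variation in
the cohomology of the symplectic form of the reduced phase space}, Invent.
Math. \textbf{69} (1982), 259--268.

\bibitem{Duren} P. Duren, \emph{Univalent Functions}, Springer, 1983.

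\bibitem{FM} M. Fradelizi and M. Meyer, \emph{Some functional inverse
Santal\'o inequalities}, Adv. Math. \textbf{218} (2008), 1430--1452.

\bibitem{Gross} R. Gross, \emph{A conformal Skorokhod embedding}, Electron.
Commun. Probab. \textbf{24} (2019).

\bibitem{Had} H. Hadwiger, \emph{Das Wills'sche Funktional}, Monatsh. Math.
\textbf{79} (1975), 213--221.

\bibitem{Kar} R. Karasev, \emph{Mahler's conjecture for some hyperplane
sections}, Israel J. Math. \textbf{241} (2021), 795--815.

\bibitem{KL} J. Kuelbs and W. V. Li, \emph{Metric entropy and the small ball
problem for Gaussian measures}, J. Funct. Anal. \textbf{116} (1993), 133--157.

\bibitem{Kup} G. Kuperberg, \emph{From the Mahler conjecture to Gauss linking
integrals}, Geom. Funct. Anal. \textbf{18} (2008), 870--892.

\bibitem{Leh1} J. Lehec, \emph{The symmetric property $(\tau)$ for the
Gaussian measure}, Ann. Fac. Sci. Toulouse Math. \textbf{17} (2008), 357--370.

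\bibitem{Leh2} J. Lehec, \emph{A direct proof of the functional Santal\'o
inequality}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 55--58.

\bibitem{Mau} B. Maurey, \emph{Some deviation inequalities}, Geom. Funct.
Anal. \textbf{1} (1991), 188--197.

\bibitem{MP} V. Milman and A. Pajor, \emph{Entropy and asymptotic geometry of
non-symmetric convex bodies}, Adv. Math. \textbf{152} (2000), 314--335.

\bibitem{Mou} J. Mourtada, \emph{Universal coding, intrinsic volumes, and
metric complexity}, arXiv:2303.07279.

\bibitem{OAI1} OpenAI, \emph{The symmetric Mahler conjecture and its equality
cases}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{The Mahler conjecture for general convex bodies},
preprint, September 2026, github.com/openai/math.

\bibitem{OAI3} OpenAI, \emph{Symplectic balls in symmetric polar products},
preprint, September 2026, github.com/openai/math.

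\bibitem{Pol} D. Pollard, \emph{Asymptotics for least absolute deviation
regression estimators}, Econometric Theory \textbf{7} (1991), 186--199.

\end{thebibliography}
\end{document}
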